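\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{cite}
\usepackage[linktocpage]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\lxi}{\langle\xi\rangle}

\begin{document}
\title[Boltzmann shock profiles of arbitrary amplitude]{Shock profiles of arbitrary amplitude for the Boltzmann equation of monatomic and polyatomic gases}
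\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study plane steady shock waves for the Boltzmann equation, both for hard spheres and for their polyatomic analogue with a continuous internal energy and $\de\geq2$ internal degrees of freedom. For every Mach number larger than one, we construct a positive continuous solution joining the two Maxwellians related by the Rankine--Hugoniot conditions. It has Gaussian tails and approaches its end states exponentially fast. As in the $L^2\cap L^\infty$ approach, we pass from integral bounds to pointwise bounds by iterating the mild formulation, but the momentum flux and the entropy production replace the $L^2$ norm, and no smallness is needed. This gives estimates in a slab that do not depend on its length. A degree argument then places the shock far from both walls.
\end{abstract}

\keywords{Boltzmann equation, shock profile, large amplitude, hard spheres, polyatomic gas}
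\maketitle
\tableofcontents

\section{Introduction}
On the scale of the mean free path, a shock wave in a gas is a continuous layer governed by the Boltzmann equation. Its structure has been a basic problem of kinetic theory since the work of Mott-Smith \cite{MS}. See \cite{Ohwada} for computations with hard spheres and \cite{KA} for a kinetic model of a polyatomic gas. For the Navier--Stokes equations, Gilbarg \cite{Gilbarg} proved in 1951 that the layer exists for shocks of any strength. The purpose of this paper is to prove the same for the Boltzmann equation.

We look for a function $F(x,\xi)\geq0$ of the position $x\in\R$ and the molecular state $\xi=(v,I)\in\Xi$ such that
\begin{equation}\label{BE}
v_1\pa_xF=Q(F,F),\qquad \lim_{x\to\pm\infty}F(x,\xi)=M_\pm(\xi).
\end{equation}
Here $v=(v_1,v_\perp)\in\R^3$ is the velocity and $I$ the internal energy. The number of internal degrees of freedom is either $\de=0$ or a real number $\de\geq2$, and
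\[
\Xi=\R^3\times\{0\},\ \ d\xi=dv\quad(\de=0),\qquad\quad
\Xi=\R^3\times[0,\infty),\ \ d\xi=I^{\de/2-1}dvdI\quad(\de\geq2).
\]
We write $|\xi|^2=|v|^2+2I$, $\lxi^2=1+|\xi|^2$, and $\xi-u=(v_1-u,v_\perp,I)$ for $u\in\R$. To a pair $(\xi,\xi_*)$ we attach
\[
V=\frac{v+v_*}2,\qquad E=\frac{|v-v_*|^2}4+I+I_*,\qquad S=\sqrt{|\xi|^2+|\xi_*|^2}.
\]
A collision preserves these three quantities and produces the states
\[
v'=V+\sqrt{R_1E}\,\omega,\quad v_*'=V-\sqrt{R_1E}\,\omega,\quad I'=R_2(1-R_1)E,\quad I_*'=(1-R_2)(1-R_1)E.
\]
The parameters $\omega,R_1,R_2$ are independent, and $\omega$ is uniform on $\Sp^2$. If $\de=0$ then $R_1=1$. If $\de\geq2$ then $R_1,R_2\in(0,1)$ have densities proportional to $R_1^{1/2}(1-R_1)^{\de-1}$ and $(R_2(1-R_2))^{\de/2-1}$. Let $\PP$ be their joint law and $\E$ the corresponding average. The collision operator is $Q(f,g)=Q_+(f,g)-f\nu_g$, where
\begin{equation}\label{defQ}
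Q_+(f,g)(\xi)=\int_\Xi\sqrt E\;\E[f(\xi')g(\xi_*')]\,d\xi_*,\qquad \nu_g(\xi)=\int_\Xi\sqrt E\,g(\xi_*)\,d\xi_*.
\end{equation}
A constant factor in \eqref{defQ} would only change the unit of length. For $\de=0$ this is the hard sphere operator. For $\de\geq2$ it is the Borgnakke--Larsen operator \cite{BL,BDLP} with the hard-sphere-like kernel, that is, the case $\alpha=1$ of \cite{DL}, whose unknown is $I^{\de/2-1}F$.

A function is called \emph{axisymmetric} if it depends on $v_\perp$ only through $|v_\perp|$. The axisymmetric Maxwellians are
\[
M_{\rho,u,T}(\xi)=\frac{c_\de\,\rho}{T^{(3+\de)/2}}\,e^{-|\xi-u|^2/(2T)},\qquad \int M_{\rho,u,T}\,d\xi=\rho,
\]
and their sound speed is $\sqrt{\gamma T}$ with $\gamma=\frac{5+\de}{3+\de}$. Along a solution of \eqref{BE}, the fluxes
\begin{equation}\label{flux}
j=\int v_1F\,d\xi,\qquad p=\int v_1^2F\,d\xi,\qquad \CE=\int v_1|\xi|^2F\,d\xi
\end{equation}
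do not depend on $x$. For $M_{\rho,u,T}$ they equal $\rho u$, $\rho(u^2+T)$ and $\rho u(u^2+(5+\de)T)$. We fix a supersonic state
\begin{equation}\label{super}
M_-=M_{\rho_-,u_-,T_-},\qquad \mathrm{Ma}:=u_-/\sqrt{\gamma T_-}>1,
\end{equation}
with fluxes $(j_-,p_-,\CE_-)$. Eliminating $\rho$ and $T$ gives a quadratic equation for $u$. It shows that exactly one other axisymmetric Maxwellian $M_+=M_{\rho_+,u_+,T_+}$ has these fluxes, namely the Rankine--Hugoniot state
\begin{equation}\label{RH}
u_+=\frac{u_-^2+(5+\de)T_-}{(4+\de)u_-},\qquad \rho_+=\frac{j_-}{u_+},\qquad T_+=u_+\Big(\frac{p_-}{j_-}-u_+\Big).
\end{equation}
It satisfies $0<u_+<\sqrt{\gamma T_+}$.

Let us review what is known about \eqref{BE} for a monatomic gas. Caflisch and Nicolaenko \cite{CN} constructed profiles of weak shocks for cutoff hard potentials. Liu and Yu proved their positivity \cite{LY04} and later studied them through invariant manifolds \cite{LY13}. Other constructions were given by M\'etivier and Zumbrun \cite{MZ} and by Pogan and Zumbrun \cite{PZ}, and Albritton, Bedrossian and Novack \cite{ABN} treated the Landau equation. All these results require $\mathrm{Ma}-1$ to be small. For large data, the steady equation has been solved in a bounded slab, by Arkeryd, Cercignani and Illner \cite{ACI} in measures for a truncated kernel, and by Arkeryd and Nouri \cite{AN} in $L^1$ with a prescribed weighted mass. To our knowledge, the existence of a shock profile without a smallness condition has remained open.

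For the polyatomic operator, Bernhoff \cite{Bernhoff} proved the compactness and coercivity properties of the linearization. Duan and Li \cite{DL} obtained global bounded solutions near equilibrium on the torus, by extending the $L^2\cap L^\infty$ method of Guo \cite{Guo} to the unbounded variable $I$. Renormalized solutions for mixtures were constructed by Luo and Nie \cite{LN}. We know of no existence theorem for \eqref{BE} with this operator, even for weak shocks.

For $b>0$ set
\[
w_b(\xi)=\lxi^2e^{b|\xi|^2}.
\]
Our results are the following two theorems.

\begin{theorem}[Existence]\label{exist}
Let $\de=0$ or $\de\geq2$. Let $M_-$ be any Maxwellian satisfying \eqref{super}, and let $M_+$ be given by \eqref{RH}. There are $a>0$ and a continuous, strictly positive, axisymmetric function $F$ on $\R\times\Xi$ such that $w_aF$ is bounded, $v_1F$ is $C^1$ in $x$, the equation $\pa_x(v_1F)=Q(F,F)$ holds at every point, and
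\begin{equation}\label{limits}
\lim_{x\to\pm\infty}\ \sup_{\xi\in\Xi}w_a(\xi)|F(x,\xi)-M_\pm(\xi)|=0.
\end{equation}
\end{theorem}

\begin{theorem}[Exponential decay]\label{decay}
For the solution of Theorem \ref{exist} there are $C,\sigma>0$ such that
\[
|F(x,\xi)-M_\pm(\xi)|\leq Ce^{-\sigma|x|}e^{-a(|v|^2+2I)}\qquad\text{for }\pm x\geq0,\ \xi\in\Xi.
\]
\end{theorem}

\begin{remark}
The constants depend on $\de$ and $M_-$. We make no claim about uniqueness or stability of the profile. The proof uses that the collision rate in \eqref{defQ} is homogeneous of degree one in $(v,\sqrt I)$, and it does not cover the other hard potentials.
\end{remark}

We denote by $C$ and $c$ positive constants that depend only on $\de$ and $M_-$, and show any further dependence by a subscript. We write $f_*=f(\xi_*)$, $f'=f(\xi')$, $f_*'=f(\xi_*')$, and $\chi$ is an indicator function. Solutions are at first defined only for $v_1\neq0$, and $\|f\|_\infty$ is the supremum of $|f|$ over that set. The entropy production and the relative entropy flux are
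\[
D(f)=\frac14\iint\sqrt E\;\E\,\Psi(ff_*,f'f_*')\,d\xi d\xi_*,\qquad
\CH(f)=\int v_1\Big(f\log\frac f{M_-}-f+M_-\Big)d\xi.
\]
Here $\Psi(\alpha,\beta)=(\alpha-\beta)\log(\alpha/\beta)$, extended to $[0,\infty)^2$ by lower semicontinuity.

We now describe the proof. Part of it resembles the scheme of Duan and Li \cite{DL}, which goes back to Vidav \cite{Vidav} and Guo \cite{Guo}. One first bounds an integral norm, and then iterates the mild formulation twice to reach a supremum norm. Two estimates make this possible in \cite{DL}: a kernel bound which is small when either $|v|$ or $I$ is large, and a weighted bound on the gain term which does not lose the collision frequency. Lemmas \ref{kernel} and \ref{gain} are analogues of these estimates that do not refer to any Maxwellian, so they can be used far from equilibrium.

We apply them in a slab $0<x<L$, with incoming data $M_-$ on the left and $\la M_-$ on the right. The momentum flux $p$ bounds the energy of the fast molecules on average over one mean free path, because collisions spread this energy over all directions. Two iterations make the bound pointwise. The main difficulty is then a possible cold dense layer, in which mass accumulates near $v_1=0$ and is invisible to $p$. Since the energy flux is positive, such a layer is crossed by much faster molecules, and we show that this forces $D\geq c\rho\log\rho$. The set where the density $\rho$ is large is therefore thin, and the mild formulation excludes it. The momentum flux, the use of mass as a space variable, and entropy production as a barrier to concentration all appear in the slab theory of \cite{ACI,AN}. Entropy was used in place of an $L^2$ norm near equilibrium in \cite{GuoQ}. Our moment estimates follow ideas of Povzner and Bobylev \cite{Bobylev}, and the use of integrals over planes is due to Carleman \cite{Carleman}.

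For $\la=1$ the only solution is $M_-$. For large $\la$ the momentum flux is too large for the solution to be close to $M_-$ anywhere. By degree theory, for some $\la$ in between there is a solution whose distance from $M_-$ on the left half of the slab is exactly a given small number. This kind of normalization on a finite interval is familiar from combustion fronts \cite{BNS}. Finally we let $L\to\infty$. The sign of the entropy flux, used as in evaporation problems \cite{BGH}, identifies the upstream state and keeps the shock away from the left wall.

Section 2 collects the properties of the collision operator. Sections 3 and 4 contain the estimates in a slab, and Section 5 the degree argument. Theorem \ref{exist} is proved in Section 6, and Theorem \ref{decay} in Section 7.

\section{Properties of the collision operator}
Parametrizing a pair of states by $(V,E,\omega,R_1,R_2)$ gives
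\begin{equation}\label{polar}
d\xi'd\xi_*'=cE^{\de+1/2}\,dV\,dE\,d\PP .
\end{equation}
Thus, under $d\xi\,d\xi_*\,d\PP$, the pairs $(\xi,\xi_*)$ and $(\xi',\xi_*')$ may be exchanged, and so may the two members of either pair. In particular $Q_+(f,g)=Q_+(g,f)$ and
\begin{equation}\label{weak}
\int\varphi\,Q_+(f,g)\,d\xi=\iint\sqrt E\,fg_*\,\E\varphi(\xi')\,d\xi d\xi_*.
\end{equation}
We shall often use $|\xi'|^2+|\xi_*'|^2=S^2$ and
\begin{equation}\label{Eup}
\sqrt E\leq|\xi-u|+|\xi_*-u|\qquad\text{for every }u\in\R.
\end{equation}

\begin{lemma}\label{basic}
{\rm(i)} Let $E>0$ and let $\mathbf e$ be a unit vector. Each of $v'\cdot\mathbf e$ and $v_*'\cdot\mathbf e$ takes its values in an interval of length $2\sqrt E$, and has a probability density bounded by $C/\sqrt E$.

{\rm(ii)} Let $f\geq0$ be axisymmetric, with $\rho=\int fd\xi>0$, $\rho u=\int v_1fd\xi$ and $\rho\vt=\int|\xi-u|fd\xi<\infty$. Then
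\begin{equation}\label{nu}
\frac\rho6\big(|\xi-u|+\vt\big)\leq\nu_f(\xi)\leq\rho|\xi|+\int|\xi_*|f_*\,d\xi_*.
\end{equation}
\end{lemma}
\begin{proof}
Given $R_1$, both variables in (i) are uniform on the interval of length $2\sqrt{R_1E}$ centred at $V\cdot\mathbf e$. Since $\E R_1^{-1/2}<\infty$, (i) follows.

The upper bound in \eqref{nu} follows from \eqref{Eup}. Since $2\sqrt E\geq(|v-v_*|^2+2I)^{1/2}$, Jensen's inequality gives $2\nu_f\geq\rho|\xi-u|$. Since $|\xi_*-u|\leq2\sqrt E+|\xi-u|$, we also get $\rho\vt\leq4\nu_f$.
\end{proof}

The next lemma estimates one collision followed by one free flight. Its constant is small for high moments in $v$ and $I$.

\begin{lemma}\label{kernel}
Let $\kappa(s)=|s|^{-1/4}e^{-|s|/24}$. For $k\geq1$ and $s\neq0$,
\[
\sqrt E\;\E\Big[\frac{|\xi'|^{2k}}{|v_1'|}\exp\Big(-\frac{|s||\xi'|}{12|v_1'|}\Big)\Big]\leq Ck^{-1/16}S^{2k}\kappa(s).
\]
\end{lemma}
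\begin{proof}
Since $|\xi'|\geq|v_1'|$, the exponential is at most $C\kappa(s)(|v_1'|/|\xi'|)^{1/4}$. By H\"older's inequality, the left side is therefore at most
\[
C\kappa(s)\big(\sqrt E\;\E|v_1'|^{-6/7}\big)^{7/8}\big(\sqrt E\;\E|\xi'|^{16k-2}\big)^{1/8}.
\]
Now $|v_1'|\leq S$ and $|\xi'|^2\leq S^2-(v_{*1}')^2$. By Lemma \ref{basic}(i), the two brackets are bounded by
\[
C\int_{-S}^S|t|^{-6/7}dt\leq CS^{1/7},\qquad C\int_{-S}^S(S^2-t^2)^{8k-1}dt\leq Ck^{-1/2}S^{16k-1}.\qedhere
\]
\end{proof}

\begin{lemma}\label{gain}
If $|f|,|g|\leq1/w_b$ and $\ep>0$, then
\[
w_b|Q_+(f,g)|\leq C_b,\qquad w_b|Q_+(f\chi_{\{|v_1|\leq\ep\}},g)|\leq C_b\,\ep.
\]
\end{lemma}
\begin{proof}
Conservation of energy gives
\[
\frac{w_b(\xi)}{w_b(\xi')w_b(\xi_*')}\leq e^{-b|\xi_*|^2}\Big(\frac1{1+(v_1')^2}+\frac1{1+(v_{*1}')^2}\Big).
\]
By Lemma \ref{basic}(i), the average of the bracket is at most $C/\sqrt E$. The bracket is also at most $2$, and $\PP(|v_1'|\leq\ep)\leq C\ep/\sqrt E$. Insert these bounds in \eqref{defQ}.
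\end{proof}

We need explicit formulas for the gain term. Let $\de\geq2$ and fix $\xi$. Then $d\xi_*=8(E-|v-V|^2-I)_+^{\de/2-1}dVdE$, where $t_+^0=\chi_{\{t>0\}}$. By \eqref{polar},
\begin{equation}\label{reppoly}
Q_+(f,g)(\xi)=c\iint E^{-\de}\big(E-|v-V|^2-I\big)_+^{\de/2-1}f'g_*'\,d\xi'd\xi_*',
\end{equation}
where $V$ and $E$ are those of the pair $(\xi',\xi_*')$. The kernel is at most $E^{-1-\de/2}$. For fixed $\xi'$, the set $\{E\leq r^2\}$ has measure at most $Cr^{3+\de}$, so
\begin{equation}\label{sing}
\int_{E\leq r^2}E^{-1-\de/2}\,d\xi_*'\leq Cr.
\end{equation}
For $\de=0$, Carleman's representation \cite{Carleman} reads, in polar coordinates centred at $v$,
\begin{equation}\label{repmono}
Q_+(f,g)(v)=c\int_{\Sp^2}(\Theta_vf)\,(\mathcal R\Theta_vg)\,d\omega,\qquad \Theta_vf(\omega)=\int_0^\infty tf(v+t\omega)\,dt.
\end{equation}
Here $\mathcal R\varphi(\omega)$ is the integral of $\varphi$ over the great circle orthogonal to $\omega$, so that $\mathcal R\Theta_vg(\omega)$ is the integral of $g$ over the plane $v+\omega^\perp$. On spherical harmonics of degree $l$, the operator $\mathcal R$ is multiplication by $2\pi P_l(0)$, where $P_l$ is the Legendre polynomial. As $P_l(0)\to0$, it is compact on $L^2(\Sp^2)$. Both formulas show that $Q_+(f,g)$ is unchanged at every point if $f$ and $g$ are modified on null sets.

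For a compact interval $J$, let $X_b(J)$ be the Banach space of pairs $(q,n)$ of continuous axisymmetric functions on $J\times\Xi$ with
\[
\|(q,n)\|_{X_b(J)}=\sup\lxi^{-1}\big(w_b|q|+|n|\big)<\infty,
\]
and put $\CQ(f,g)=(Q_+(f,g),\nu_g)$.

\begin{lemma}\label{compact}
Let $f_m$, $m\geq1$, be axisymmetric functions on $J\times\Xi$ which are Lipschitz in $x$ for $v_1\neq0$. Assume that $w_b|f_m|+w_b\lxi^{-1}|v_1\pa_xf_m|$ is uniformly bounded, and assume the same of $g_m$. Then $\CQ(f_m,g_m)\in X_b(J)$. Along a subsequence, $f_m(x)\rightharpoonup f(x)$ and $g_m(x)\rightharpoonup g(x)$ weakly-$*$ in $L^\infty(\Xi)$ for every $x\in J$, and $\CQ(f_m,g_m)\to\CQ(f,g)$ in $X_b(J)$.
\end{lemma}
\begin{proof}
Splitting at $|v_1|=|x-x'|^{1/2}$ shows that $f_m$ and $g_m$ are uniformly H\"older continuous from $J$ to $L^1(\Xi)$. By the Arzel\`a--Ascoli theorem in the weak-$*$ topology, there is a subsequence along which $f_m(x_m)\rightharpoonup f(x)$ and $g_m(x_m)\rightharpoonup g(x)$ whenever $x_m\to x$. We claim that
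\begin{equation}\label{cc}
\CQ(f_m,g_m)(x_m,\xi_m)\to\CQ(f,g)(x,\xi)\qquad\text{whenever }(x_m,\xi_m)\to(x,\xi).
\end{equation}
For the second component this is clear. If $\de\geq2$, the kernel in \eqref{reppoly} at $\xi_m$ converges almost everywhere to the kernel at $\xi$. By \eqref{sing} and dominated convergence, it converges in $L^1$ with the weight $1/(w_b(\xi')w_b(\xi_*'))$. Since $f_m(x_m)\otimes g_m(x_m)$ converges weakly-$*$, \eqref{cc} follows. If $\de=0$, then $\Theta_{v_m}f_m(x_m)$ is bounded in $L^\infty(\Sp^2)$. Its integral against a continuous function $\varphi$ is
\[
\int f_m(x_m,v_m+z)\,\varphi(z/|z|)\,|z|^{-1}dz,
\]
so it converges weakly to $\Theta_vf(x)$. The same holds for $g_m$, and \eqref{cc} follows from \eqref{repmono} and the compactness of $\mathcal R$.

Applied to constant sequences, this argument shows that each $\CQ(f_m,g_m)$ is continuous. By \eqref{cc}, the convergence is locally uniform. For large $|\xi|$ we use Lemma \ref{gain} and the uniform expansion
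\[
\nu_{g_m}=(|v|^2/4+I)^{1/2}\int g_m\,d\xi_*+O(1),
\]
in which the integral converges uniformly in $x$. After division by $\lxi$, these give convergence in $X_b(J)$.
\end{proof}

We close the section with some facts about Maxwellians. Set
\[
d(f)=\int\lxi^3|f-M_-|\,d\xi,\qquad \mathcal N=\operatorname{span}\{1,v_1,|\xi|^2\}.
\]

\begin{lemma}\label{maxw}
{\rm(i)} Let $f\geq0$ be continuous and not identically zero. If $Q_+(f,f)$ vanishes wherever $f$ does, then $f>0$.

{\rm(ii)} Let $f\geq0$ be axisymmetric, with positive mass and with $w_bf$ bounded for some $b>0$. If $D(f)=0$, then $f$ is a Maxwellian almost everywhere.

{\rm(iii)} The quadratic form $\psi\mapsto\int v_1\psi^2M\,d\xi$ on $\mathcal N$ is positive definite for $M=M_-$ and nondegenerate for $M=M_+$.

{\rm(iv)} If $\eta>0$ is small enough, $M_-$ is the only axisymmetric Maxwellian $M$ with $d(M)\leq\eta$ and $\CH(M)\leq0$.
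\end{lemma}
\begin{proof}
(i) Let $U=\{f>0\}$, an open set. If $\de=0$ and $U$ contains a ball, then by \eqref{repmono} it contains the concentric open ball of $\sqrt2$ times the radius. If $\de\geq2$ and $(v_0,I_0)\in U$ with $I_0>0$, then by \eqref{reppoly} $U$ contains $\{|v-v_0|^2+I<2I_0\}$. In both cases, iteration gives $U=\Xi$.

(ii) We have $f'f_*'=ff_*$ almost everywhere. So $f$ agrees almost everywhere with the continuous function $Q_+(f,f)/\nu_f$, which is positive by (i). Its logarithm is a collision invariant, hence a linear combination of $1$, $v$ and $|\xi|^2$; see \cite{CIP} for $\de=0$ and \cite{BDLP,Bernhoff} for $\de\geq2$.

(iii) For $M=M_{\rho,u,T}$, the functions $1$, $(v_1-u)/\sqrt T$ and $(|\xi-u|^2/T-3-\de)/\sqrt{6+2\de}$ are orthonormal for $\rho^{-1}Md\xi$. In this basis, the form divided by $\rho$ is tridiagonal, with diagonal entries $u$ and off-diagonal entries $\sqrt T$ and $\sqrt{2T/(3+\de)}$. Its eigenvalues are $u$ and $u\pm\sqrt{\gamma T}$.

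(iv) If $d(M)$ is small, the parameters of $M$ are close to those of $M_-$, so $M=M_-e^\psi$ with $\psi$ small in $\mathcal N$. Then $\CH(M)=\frac12\int v_1\psi^2M_-d\xi+O(\|\psi\|_{\mathcal N}^3)$, and (iii) applies.
\end{proof}

\section{Entropy and moment estimates in a slab}
For $L>0$ and $\la\geq1$, consider the problem
\begin{equation}\label{slab}
\begin{cases}
v_1\pa_xF=Q(F,F),&0<x<L,\\
F(0,\xi)=M_-(\xi),&v_1>0,\\
F(L,\xi)=\la M_-(\xi),&v_1<0.
\end{cases}
\end{equation}
By a \emph{solution} we mean an axisymmetric function $F\geq0$, Lipschitz in $x$ for each $\xi$ with $v_1\neq0$, which satisfies \eqref{slab} and for which $w_bF$ is bounded for some $b>0$. We abbreviate $Q_+=Q_+(F,F)$ and $\nu=\nu_F$. These functions are continuous by Lemma \ref{compact}. The fluxes \eqref{flux} are constant by \eqref{weak}.

\begin{lemma}\label{entropy}
Every solution of \eqref{slab} satisfies, for $0\leq x_1\leq x_2\leq L$,
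\begin{equation}\label{Hthm}
\int_{x_1}^{x_2}D(F)\,dx=\CH(F(x_1))-\CH(F(x_2)),\qquad j\log\la-(\la-1)j_-\leq\CH(F(x_1))\leq0.
\end{equation}
If $\la=1$, then $F=M_-$.
\end{lemma}
\begin{proof}
For $v_1\neq0$ the function $G=F/M_-$ is positive, because the incoming data are, and
\[
\int_{x_1}^{x_2}(Q_+-\nu F)\log G\,dx=\Big[v_1(F\log G-F+M_-)\Big]_{x_1}^{x_2}.
\]
The right side, $\nu F|\log G|$ and $Q_+\log^+G$ all have Gaussian decay in $\xi$. Hence $Q_+|\log G|$ is integrable in $(x,\xi)$. We may therefore integrate in $\xi$ and symmetrize, which gives the identity in \eqref{Hthm}.

The integrand of $\CH(F(0))$ vanishes for $v_1>0$ and is nonpositive for $v_1<0$. In the same way, at $x=L$,
\[
0\leq\int v_1\Big(F\log\frac F{\la M_-}-F+\la M_-\Big)d\xi=\CH(F(L))-j\log\la+(\la-1)j_-.
\]
As $\CH(F(x))$ is nonincreasing, the inequalities follow. If $\la=1$, then $D(F)=0$ for almost every $x$, so $Q(F,F)=0$ almost everywhere. Thus $F(\cdot,\xi)=M_-(\xi)$ for almost every $\xi$. Then $Q_+=\nu M_-$ everywhere, and \eqref{slab} gives $F=M_-$.
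\end{proof}

By \eqref{super}, $\CE_--p_-^2/j_-=j_-T_-(3+\de-T_-/u_-^2)>0$. Define $\la_1>1$ and $\rho_0>0$ by
\begin{equation}\label{la1}
\la_1\int_{v_1<0}v_1^2M_-\,d\xi=3p_-,\qquad \rho_0=\frac{j_-^2}{8p_-}.
\end{equation}
We call a solution of \eqref{slab} \emph{admissible} if $L\geq1/\rho_0$, $1\leq\la\leq\la_1$ and
\begin{equation}\label{adm}
j\geq\frac{j_-}2,\qquad p\leq2p_-,\qquad \CE-\frac{p^2}j\geq\frac12\Big(\CE_--\frac{p_-^2}{j_-}\Big).
\end{equation}
In the rest of this section and in Section 4, $F$ is an admissible solution. The constants do not depend on $F$, $L$ or $\la$.

Let $\rho,u,\vt$ be the functions of $x$ associated with $F$ as in Lemma \ref{basic}. Since $j^2\leq\rho p$,
\[
\rho\geq\rho_0,\qquad 0<u=j/\rho\leq p/j\leq4p_-/j_-.
\]
Set $A=12p_-/j_-$. Then $A\geq2u$, and with \eqref{nu} we obtain
\begin{equation}\label{A}
\rho A^2\geq8p,\qquad \frac\nu\rho\geq\frac{|\xi|}{12}\quad\text{for }|\xi|\geq A.
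\end{equation}
We use the variable $y=\int_0^x\rho\,dx'$. It ranges over an interval $[0,Y]$ with $Y\geq1$. For $v_1>0$, the mild form of \eqref{slab} is
\begin{equation}\label{mild}
F(y,\xi)=M_-(\xi)\exp\Big(-\frac1{v_1}\int_0^y\frac\nu\rho\Big)+\int_0^y\frac1{v_1}\exp\Big(-\frac1{v_1}\int_{y'}^y\frac\nu\rho\Big)\frac{Q_+}\rho(y',\xi)\,dy'.
\end{equation}
For $v_1<0$ one integrates from $Y$ instead, with datum $\la M_-$. We refer to both formulas as \eqref{mild}. Finally, put
\[
m_k^r(y)=\int_{|\xi|\geq r}|\xi|^{2k}F\,d\xi,\qquad \mu(y)=\frac1\rho\int|\xi|F\,d\xi.
\]

The first step is to show that a fast molecule has many collisions from which both molecules leave with a large first velocity component.

\begin{lemma}\label{partner}
There is $c_0>0$ with the following property. At any point $y$, if $\rho r^2\geq8p$ and $|\xi|\geq r$, then
\[
\int_{E\geq S^2/20}F_*\,d\xi_*\geq\frac\rho4.
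\]
Whenever $E\geq S^2/20>0$, we have $\PP\big(|v_1'|\geq c_0S,\ |v_{*1}'|\geq c_0S\big)\geq1/2$.
\end{lemma}
\begin{proof}
The set $\{|v_{*1}|>r/2\}$ has mass at most $4p/r^2\leq\rho/2$. By symmetry, at least half of the remaining mass has $v_\perp\cdot v_{*\perp}\leq0$. For such $\xi_*$ we have $|v_{*1}|\leq|\xi|/2$, and hence
\[
2v\cdot v_*\leq2|\xi||v_{*1}|\leq\tfrac45\big(|\xi|^2+v_{*1}^2\big)\leq\tfrac45S^2.
\]
Thus $4E\geq S^2-2v\cdot v_*\geq S^2/5$. The last assertion follows from Lemma \ref{basic}(i).
\end{proof}

This gives the integral estimate from which the iteration starts.

\begin{lemma}\label{average}
For every interval $J=[y_0,y_0+1]\subset[0,Y]$, we have $\int_Jm_1^A\,dy\leq C$.
\end{lemma}
\begin{proof}
Let $\bar\mu=\int_J\mu\,dy$. By \eqref{nu}, $\int_J\nu/\rho\,dy\leq|\xi|+\bar\mu$. Keeping only $y'\in J$ in \eqref{mild}, we get
\[
2p\geq\int_{v_1>0}v_1^2F(y_0+1)\,d\xi+\int_{v_1<0}v_1^2F(y_0)\,d\xi\geq\int_J\frac1\rho\int|v_1|e^{-(|\xi|+\bar\mu)/|v_1|}Q_+\,d\xi\,dy.
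\]
Let $r\geq A$. Apply \eqref{weak}, and keep only the collisions with $|\xi|\geq r$, $E\geq S^2/20$ and $|v_1'|\geq c_0S$. For these,
\[
\sqrt E\,|v_1'|e^{-(|\xi'|+\bar\mu)/|v_1'|}\geq c|\xi|^2e^{-\bar\mu/(c_0r)}.
\]
By Lemma \ref{partner} and \eqref{A}, it follows that
\begin{equation}\label{av}
\int_Jm_1^r\,dy\leq Ce^{\bar\mu/(c_0r)}\qquad(r\geq A).
\end{equation}
Also $\mu\leq r+m_1^r/(\rho_0r)$. If $\bar\mu\geq2A$, the choice $r=\bar\mu/2$ gives $\bar\mu\leq\bar\mu/2+C/\bar\mu$. So $\bar\mu\leq C$ in all cases, and \eqref{av} with $r=A$ proves the lemma.
\end{proof}

\begin{lemma}\label{moments}
For all $y\in[0,Y]$ and all integers $k\geq1$,
\[
m_k^{4A}(y)\leq C_k,\qquad \frac c{\rho(y)}\leq\vt(y)\leq C.
\]
\end{lemma}
\begin{proof}
Let $r\geq A$. Multiply \eqref{mild} by $|\xi|^{2k}\chi_{\{|\xi|\geq r\}}$ and integrate. Using \eqref{A}, \eqref{weak} and Lemma \ref{kernel}, we obtain
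\begin{equation}\label{iter}
m_k^r(y)\leq\la_1\int|\xi|^{2k}M_-\,d\xi+Ck^{-1/16}\int_0^Y\kappa(y-y')\Big(\frac1\rho\iint_{S\geq r}S^{2k}FF_*\,d\xi d\xi_*\Big)(y')\,dy'.
\end{equation}
In the double integral we may assume $|\xi_*|\leq|\xi|$, at the cost of a factor $2$. Then $S^2\leq2|\xi|^2$. Extending $m_1^r$ by zero outside $[0,Y]$, we find $m_1^{2r}\leq C+C\kappa*m_1^r$. Two iterations give
\[
m_1^{4A}\leq C+C(\kappa*\kappa)*m_1^A.
\]
Since $e^{|s|/48}\kappa\in L^2(\R)$, we have $\kappa*\kappa(s)\leq Ce^{-|s|/48}$. Hence $m_1^{4A}\leq C$ by Lemma \ref{average}. Consequently $\mu\leq C$ and $\vt\leq\mu+u\leq C$.

If $|\xi_*|\leq|\xi|$, then $S^{2k}\leq|\xi|^{2k}+2^k|\xi|^{2k-1}|\xi_*|$. Using the bounds on $\mu$ and $m_1^{4A}$, we get
\[
\frac1\rho\iint_{S\geq8A}S^{2k}FF_*\,d\xi d\xi_*\leq2\int_{|\xi|\geq4A}\big(|\xi|^{2k}+2^k\mu|\xi|^{2k-1}\big)F\,d\xi\leq3m_k^{8A}+C_k.
\]
So \eqref{iter} gives $\sup m_k^{8A}\leq C_k+Ck^{-1/16}\sup m_k^{8A}$. The supremum is finite, and the last term is absorbed when $k$ is large. This proves $m_k^{4A}\leq C_k$ for large $k$, and hence for all $k$.

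Finally, by \eqref{adm},
\[
\int v_1|\xi-u|^2F\,d\xi=\CE-2up+u^2j\geq\CE-\frac{p^2}j\geq c.
\]
For $r\geq4A$, the left side is at most $Cr^2\rho\vt+Cr^{-1}m_2^{4A}$. A large fixed $r$ yields $\rho\vt\geq c$.
\end{proof}

\section{Uniform $L^\infty$ bounds}
So far there is no bound on the mass of the slow molecules. We first show that a large density is costly in entropy.

\begin{lemma}\label{production}
There is a constant $\rho_1\geq2$ such that $D(F)\geq c\rho\log\rho$ at every point where $\rho\geq\rho_1$. Consequently,
\begin{equation}\label{thin}
\int_{\{\rho\geq\rho_1\}}\log\rho\,dy\leq C.
\end{equation}
\end{lemma}
\begin{proof}
Fix $y$ and let $n(r)=\int_{|\xi|\geq r}Fd\xi$. By \eqref{adm}, $c\leq\CE^2\leq p\int|\xi|^4Fd\xi$. Since $m_3^{4A}\leq C$, there is a constant $A_1$ such that
\[
c\leq\int_{|\xi|\leq A_1}|\xi|^4F\,d\xi\leq4\int_0^{A_1}r^3n(r)\,dr.
\]
Hence $r^3n(r)\geq c$ for some $r\in(0,A_1]$. As $n(r)\leq\rho$, this implies
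\begin{equation}\label{rr}
\rho r^2\geq c\rho^{1/3}.
\end{equation}
For large $\rho$, Lemma \ref{partner} therefore applies with this $r$.

Let $U$ be the set of pairs of states whose first velocity components both have modulus at least $c_0r$. We compare the rates of the collisions that end in $U$ and of those that start in $U$:
\begin{align*}
\alpha&=\iint\sqrt E\;\E\big[\chi_U(\xi',\xi_*')FF_*\big]d\xi d\xi_*,\\
\beta&=\iint\sqrt E\;\E\big[\chi_U(\xi',\xi_*')F'F_*'\big]d\xi d\xi_*=\iint_U\sqrt E\,FF_*\,d\xi d\xi_*.
\end{align*}
By Lemma \ref{partner},
\[
\alpha\geq c\,r\,n(r)\rho\geq c\rho r^{-2}\geq c\rho.
\]
On the other hand, $\{|v_1|\geq c_0r\}$ has mass at most $p/(c_0r)^2$. By \eqref{Eup} and Lemma \ref{moments},
\[
\beta\leq\frac{2p}{(c_0r)^2}\Big(\frac{4Ap}{(c_0r)^2}+C\Big)\leq Cr^{-4}.
\]
So $\alpha/\beta\geq c\rho^{1/3}$ by \eqref{rr}. The function $\Psi$ is nonnegative, convex and homogeneous of degree one. Restricting the integral defining $D$ to $(\xi',\xi_*')\in U$ and using Jensen's inequality, we obtain, for large $\rho$,
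\[
4D(F)\geq\Psi(\alpha,\beta)\geq c\rho\log\rho.
\]
Since $dy=\rho\,dx$, and $\int_0^LD(F)dx\leq(\la_1-1)j_-$ by Lemma \ref{entropy}, \eqref{thin} follows.
\end{proof}

\begin{lemma}\label{density}
We have $\rho\leq C$, and $\nu\geq c_*\lxi$ with a constant $c_*>0$.
\end{lemma}
\begin{proof}
Let $N=\max\rho=\rho(y_0)$. We may assume $N\geq\rho_1^2$. Put
\[
\tau(y)=\frac1{12}\Big|\int_{y_0}^y\vt\,dy'\Big|.
\]
By Lemma \ref{moments}, $\vt\geq c/N$ everywhere, and $\vt\geq c/\rho_1$ outside the set $\{\rho\geq\rho_1\}$. That set has bounded measure by \eqref{thin}. Thus
\begin{equation}\label{tau}
\tau(y)\geq\frac{c|y-y_0|}N,\qquad \tau(y)\geq c|y-y_0|-C.
\end{equation}
The mass of $\{|v_1|\geq1\}$ is at most $p$. For $|v_1|\leq1$ we use \eqref{mild} at $y_0$. Since $\nu/\rho\geq\vt/6$, the factor multiplying $Q_+/\rho$ is at most
\[
\frac1{|v_1|}e^{-2\tau/|v_1|}\leq\frac{e^{-\tau}}{|v_1|+\tau}.
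\]
By Lemma \ref{basic}(i),
\[
\sqrt E\;\E\frac1{|v_1'|+\tau}\leq C\int_{-\sqrt E}^{\sqrt E}\frac{dt}{|t|+\tau}=2C\log\Big(1+\frac{\sqrt E}\tau\Big).
\]
By \eqref{Eup}, the mean of $\sqrt E$ under the probability measure $\rho^{-2}FF_*d\xi d\xi_*$ is at most $2\vt$. So \eqref{weak} and Jensen's inequality give
\begin{equation}\label{N}
N\leq C+C\int_0^Y\rho\,e^{-\tau}\log\Big(1+\frac{2\vt}\tau\Big)dy.
\end{equation}

We split this integral into three parts. By \eqref{tau}, the logarithm is at most $\log(1+CN/|y-y_0|)$. Hence the set $\{|y-y_0|\leq1/N\}$ contributes at most $C\log N$, and the set $\{\rho\leq\sqrt N\}$ contributes at most $C\sqrt N\log N$. Let $B$ be the remaining set. Then $|B|\leq C/\log N$ by \eqref{thin}, and $\tau\geq cN^{-2}$ on $B$. Note that $\vt=12|d\tau/dy|$, and that $\tau$ is monotone on each side of $y_0$. Using $\log(1+t)\leq Ct^{1/3}$ and H\"older's inequality, we bound the contribution of $B$ by
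\[
CN|B|^{2/3}\Big(\int_Be^{-3\tau}\frac\vt\tau\,dy\Big)^{1/3}\leq\frac{CN}{(\log N)^{2/3}}\Big(\int_{cN^{-2}}^\infty e^{-3\tau}\frac{d\tau}\tau\Big)^{1/3}\leq\frac{CN}{(\log N)^{1/3}}.
\]
Thus \eqref{N} becomes $N\leq C\sqrt N\log N+CN(\log N)^{-1/3}$, and so $N\leq C$. Then $\vt\geq c$ by Lemma \ref{moments}, and \eqref{nu} gives the bound on $\nu$.
\end{proof}

\begin{lemma}\label{gauss}
There is a constant $b>0$ such that $\int e^{b|\xi|^2}F\,d\xi\leq C$ on $[0,L]$.
\end{lemma}
\begin{proof}
Let $z_k=\sup_y\int|\xi|^{2k}Fd\xi$. By Lemmas \ref{moments} and \ref{density}, $z_k\leq C_k$ for all $k\geq0$. For $k\geq1$, \eqref{iter} with $r=A$ gives
\[
z_k\leq C_0^kk!+Ck^{-1/16}\sum_{i=0}^k\binom kiz_iz_{k-i}
\]
with a constant $C_0$. Put $\zeta_k=(k+1)^2b^kz_k/k!$. Since $\sum_i(i+1)^{-2}(k-i+1)^{-2}\leq C(k+1)^{-2}$,
\[
\zeta_k\leq(k+1)^2(C_0b)^k+C'k^{-1/16}\max_{0\leq i\leq k}\zeta_i\zeta_{k-i},
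\]
with $C'$ independent of $b$. Fix a constant $Z\geq2$ which bounds $z_0$, and then $k_0$ with $C'k_0^{-1/16}Z\leq1/2$. Choose $b$ so small that $\zeta_k\leq Z$ for $k\leq k_0$ and $(k+1)^2(C_0b)^k\leq1$ for all $k\geq1$. If $k>k_0$ and $\zeta_i\leq Z$ for $i<k$, then $\zeta_k\leq1+\frac12\max\{Z,\zeta_k\}$, and so $\zeta_k\leq Z$. Summing the exponential series proves the lemma.
\end{proof}

With this $b$, we fix for the rest of the paper
\[
0<a<\min\Big\{b,\frac1{2T_-},\frac1{2T_+}\Big\},\qquad w=w_a.
\]

\begin{proposition}\label{sup}
There is a constant $C_*$ such that every admissible solution for which $wF$ is bounded satisfies
\begin{equation}\label{bounds}
wF\leq C_*,\qquad wQ_++\nu\leq C_*\lxi,\qquad \nu\geq c_*\lxi.
\end{equation}
\end{proposition}
\begin{proof}
Let $h=wF$ and $\Lambda=2+\sup h$. By Lemma \ref{gauss}, $\int h\,d\xi\leq C$. We return to the variable $x$. By Lemma \ref{density},
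\begin{equation}\label{hmild}
h(x,\xi)\leq\la_1wM_-+\int_0^L\frac1{|v_1|}e^{-c_*\lxi|x-x'|/|v_1|}\,(wQ_+)(x',\xi)\,dx'.
\end{equation}
In particular $\Lambda\leq C+C\sup wQ_+$. We shall use the inequalities $w(\xi)\leq w(\xi')w(\xi_*')$ and $w(\xi')\leq w(\xi)w(\xi_*)$.

If $\de\geq2$, then \eqref{reppoly} and \eqref{sing} give, for every $r>0$,
\[
wQ_+\leq Q_+(h,h)\leq Cr\Lambda+Cr^{-2-\de}.
\]
A small fixed $r$ yields $\Lambda\leq C$.

Let $\de=0$. By \eqref{weak} and Lemma \ref{basic}(i), the integral of $wQ_+$ over the region between two parallel planes at distance $t$ is at most $Ct(\int hd\xi)^2$. Since $Q_+$ is continuous, Fatou's lemma shows that the integral of $wQ_+$ over any plane is at most $C$. Let $\ep=\Lambda^{-2}$ and $\tilde h=h\chi_{\{|v_1|>\ep\}}$. For $|v_1|>\ep$, the kernel in \eqref{hmild} is at most
\[
\frac{Ce^{-c|x-x'|}}{\ep+|x-x'|}.
\]
Hence the integral of $\tilde h$ over any plane is at most $C\log\Lambda$. In other words, $\mathcal R\Theta_v\tilde h\leq C\log\Lambda$. As $\int\mathcal R\varphi\,d\omega=2\pi\int\varphi\,d\omega$, also $\int\Theta_v\tilde h\,d\omega\leq C\log\Lambda$. By \eqref{repmono} and Lemma \ref{gain},
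\[
wQ_+\leq Q_+(\tilde h,\tilde h)+2wQ_+(F\chi_{\{|v_1|\leq\ep\}},F)\leq C(\log\Lambda)^2+C\ep\Lambda^2.
\]
Thus $\Lambda\leq C+C(\log\Lambda)^2$, and again $\Lambda\leq C$.

The other two bounds in \eqref{bounds} follow from Lemmas \ref{gain} and \ref{density} and from \eqref{nu}.
\end{proof}

\section{Existence in a slab}
Fix $\eta\in(0,d(M_+))$ so small that Lemma \ref{maxw}(iv) holds, and that the fluxes of every $f$ with $d(f)\leq\eta$ satisfy \eqref{adm}. For a function $F$ on $[0,L]\times\Xi$, set
\[
\Delta(F)=\max_{0\leq x\leq L/2}d(F(x)).
\]

\begin{proposition}\label{degree}
For every $L\geq1/\rho_0$ there are $\la\in[1,\la_1]$ and an admissible solution $F_L$ of \eqref{slab} which satisfies \eqref{bounds} and $\Delta(F_L)=\eta$.
\end{proposition}
\begin{proof}
Let $X=X_a([0,L])$. Consider the bounded open set and the arc
\begin{gather*}
\mathcal B=\big\{(q,n)\in X:\ \|(q,n)\|_X<2C_*,\ \inf\lxi^{-1}n>c_*/2\big\},\\
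\Gamma=\{(t,1):0\leq t\leq1\}\cup\{(1,\la):1\leq\la\leq\la_1\}.
\end{gather*}
For $s=(t,\la)\in\Gamma$ and $z=(q,n)\in\overline{\mathcal B}$, let $F=F[s,z]$ solve the linear equation
\[
v_1\pa_xF+tnF=t|q|
\]
with the boundary conditions of \eqref{slab}. Then
\[
0\leq F\leq\la M_-+\sup_x\frac{|q|}n\leq\frac Cw,\qquad |v_1\pa_xF|\leq\frac{C\lxi}w.
\]
Define $\CT(s,z)=\CQ(F,F)$. By Lemma \ref{compact}, the range of $\CT$ is relatively compact in $X$.

If $(s_m,z_m,x_m)\to(s,z,x)$, the explicit formula for $F$ shows that $F[s_m,z_m](x_m,\xi)\to F[s,z](x,\xi)$ whenever $v_1\neq0$. By dominated convergence, $\Delta(F[s,z])$ is continuous in $(s,z)$. By Lemma \ref{compact}, so is $\CT$. In particular,
\[
\CO=\{(s,z)\in\Gamma\times\mathcal B:\ \Delta(F[s,z])<\eta\}
\]
is open in $\Gamma\times X$. If $z=\CT(s,z)$, then $F[s,z]$ solves $v_1\pa_xF=tQ(F,F)$.

Suppose that no point of the boundary of $\CO$ in $\Gamma\times X$ satisfies $z=\CT(s,z)$. By the homotopy invariance of the Leray--Schauder degree \cite{LS}, the degree of $z\mapsto z-\CT(s,z)$ at $0$ on the slice $\CO_s=\{z:(s,z)\in\CO\}$ is then independent of $s$. We compute it at the two ends of $\Gamma$.

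At $s=(0,1)$ we have $F[s,z]=M_-$ for all $z$, so $\CT(s,\cdot)$ is the constant $z_-=\CQ(M_-,M_-)$. Since $M_-$ is itself an admissible solution, $z_-\in\mathcal B$ by \eqref{bounds}. So the degree is $1$. At $s=(1,\la_1)$, a fixed point in $\CO_s$ would give a solution of \eqref{slab} with $p\leq2p_-$, by the choice of $\eta$. But evaluating $p$ at $x=L$ gives $p\geq3p_-$, by \eqref{la1}. So the degree is $0$.

This contradiction shows that there is a fixed point $(s,z)$ on the boundary of $\CO$. Let $F=F[s,z]$. If $\la=1$, then $F=M_-$: this is clear for $t=0$, and follows for $t>0$ from Lemma \ref{entropy} on a slab of length $tL$. Then $z=z_-$ and $(s,z)\in\CO$, which is impossible. Hence $t=1$, and $F$ solves \eqref{slab} with $\Delta(F)\leq\eta$. It is therefore admissible, and Proposition \ref{sup} gives \eqref{bounds}. In particular $z\in\mathcal B$. Since $(s,z)\notin\CO$, we conclude that $\Delta(F)=\eta$.
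\end{proof}

\section{Existence on the whole line}
Call a nonnegative axisymmetric solution of $v_1\pa_xF=Q(F,F)$ on an interval \emph{controlled} if it satisfies \eqref{bounds} and, for all $x_1\leq x_2$ in the interval,
\begin{equation}\label{control}
\int_{x_1}^{x_2}D(F)\,dx\leq\CH(F(x_1))-\CH(F(x_2)),\qquad -\la_1j_-\leq\CH(F(x_1))\leq0.
\end{equation}
The solutions $F_L$ and their translates are controlled.

\begin{lemma}\label{limit}
Let $F_m$ be controlled solutions on intervals which exhaust $\R$. Then there are a subsequence and a controlled solution $F$ on $\R$ such that $\|w(F_m(x)-F(x))\|_\infty\to0$ locally uniformly in $x$. The same holds on $[0,\infty)$ for solutions on $[0,L_m]$, $L_m\to\infty$, with incoming datum $M_-$ at $x=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{compact} and a diagonal argument, we may assume that $(q_m,\nu_m)=\CQ(F_m,F_m)$ converges in $X_a(J)$ for every compact $J$. We have
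\[
v_1\pa_x(F_m-F_n)+\nu_m(F_m-F_n)=q_m-q_n-(\nu_m-\nu_n)F_n.
\]
Integrate backward along the characteristic over a distance $\ell$. In the second case, stop at $x=0$ if it is reached first, since the difference vanishes there. As $\nu_m\geq c_*\lxi\geq c_*|v_1|$, we get
\[
\limsup_{m,n\to\infty}\ \sup_{x\in J}\|w(F_m(x)-F_n(x))\|_\infty\leq2C_*e^{-c_*\ell}
\]
for every $\ell$. Thus the sequence converges, and the limit solves the equation and satisfies \eqref{bounds}. The fluxes, $d$ and $\CH$ pass to the limit by dominated convergence, and \eqref{control} follows from Fatou's lemma.
\end{proof}

A controlled solution on $\R$ satisfies, for $v_1\neq0$,
\begin{equation}\label{entire}
F(x,\xi)=\int_0^\infty\exp\Big(-\int_0^t\nu(x-v_1s,\xi)\,ds\Big)Q_+(x-v_1t,\xi)\,dt.
\end{equation}
The right side is continuous on all of $\R\times\Xi$, and we use it to define $F=Q_+/\nu$ at $v_1=0$. Then $\pa_x(v_1F)=Q(F,F)$ holds everywhere. If $F(x,\xi)=0$, then $Q_+(x,\xi)=0$ by \eqref{entire}. Since $\nu>0$, the function $F(x,\cdot)$ is not identically zero, so $F>0$ by Lemma \ref{maxw}(i).

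\begin{proof}[Proof of Theorem \ref{exist}]
It remains to find a controlled solution on $\R$ which satisfies \eqref{limits}. Choose $x_L\in[0,L/2]$ with $d(F_L(x_L))=\eta$. We let $L\to\infty$, passing to subsequences when needed.

\emph{Step 1: the fluxes of $F_L$ tend to those of $M_-$.} The function $\CH(F_L(x))$ is nonincreasing and uniformly bounded. So for large $L$ there is $z_L\in[L/4,L/2-1]$ with
\[
\CH(F_L(z_L))-\CH(F_L(z_L+1))\leq C/L.
\]
By Lemma \ref{limit}, $F_L(z_L+\cdot)$ converges to a controlled solution $\bar F$. For almost every $x\in[0,1]$ it satisfies $D(\bar F(x))=0$, $d(\bar F(x))\leq\eta$ and $\CH(\bar F(x))\leq0$. By Lemma \ref{maxw}(ii) and (iv) and by continuity, $\bar F=M_-$ on $[0,1]$. This proves the claim, and shows also that $\CH(F_L(z_L))\to0$.

\emph{Step 2: $x_L\to\infty$.} By monotonicity and Step 1, $\CH(F_L(x))\to0$ uniformly on $[0,L/4]$. Hence any limit $\tilde F$ of $F_L$ on $[0,\infty)$ satisfies $\CH(\tilde F)=0$ and $d(\tilde F)\leq\eta$, and $D(\tilde F)=0$ almost everywhere. As in Step 1, $d(\tilde F(x))=0$ for all $x$. If $x_L$ had a finite limit point, $d(\tilde F)$ would equal $\eta$ there, a contradiction.

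\emph{Step 3: the end states.} Both $x_L$ and $L-x_L$ tend to infinity. So $F_L(x_L+\cdot)$ converges to a controlled solution $F$ on $\R$. Its fluxes are $(j_-,p_-,\CE_-)$, and
\begin{equation}\label{pin}
d(F(0))=\eta,\qquad d(F(x))\leq\eta\quad\text{for }x\leq0.
\end{equation}
Let $x_m\to+\infty$ or $x_m\to-\infty$. Since $\CH(F(x))$ is monotone and bounded, any limit of $F(x_m+\cdot)$ has constant $\CH$, and hence zero entropy production. For almost every $x$ it is then a Maxwellian with the fluxes of $M_-$. By continuity it is identically $M_-$ or identically $M_+$. Therefore
\[
\min_\pm\|w(F(x)-M_\pm)\|_\infty\to0\qquad\text{as }|x|\to\infty.
\]
As $d(F(x))$ is continuous, $F(x)$ converges at each end to just one of $M_-$ and $M_+$.

At $-\infty$ the limit is $M_-$, by \eqref{pin} and $\eta<d(M_+)$. Suppose that the limit at $+\infty$ were also $M_-$. Then \eqref{control} would give $\int_\R D(F)dx=0$. As before, $F$ would be identically $M_-$, contrary to $d(F(0))=\eta$. Hence the limit at $+\infty$ is $M_+$, and \eqref{limits} holds.
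\end{proof}

\section{Exponential decay}
In this section $M$ is either $M_-$ or $M_+$, and $T$ is its temperature. We combine the $L^2$ coercivity of the linearized operator with the $L^\infty$ estimates of Section 2. Put
\[
Kg=2Q_+(M,g)-M\nu_g,\qquad \CG q(x,\xi)=\int_0^\infty e^{-\nu_M(\xi)t}q(x-v_1t,\xi)\,dt.
\]
By \eqref{nu}, $\nu_M$ is comparable to $\lxi$. By Lemma \ref{gain},
\begin{equation}\label{Kb}
\|w_bKg\|_\infty\leq C_b\|w_bg\|_\infty\qquad\text{for every }0<b<1/(2T).
\end{equation}
Let $\FP_1$ be the orthogonal projection of $L^2(M^{-1}d\xi)$ onto $M\operatorname{span}\{1,v,|\xi|^2\}$, and let $\FP_2g=g-\FP_1g$. We use the coercivity estimate
\begin{equation}\label{gap}
\int(\nu_Mg-Kg)\,g\,M^{-1}d\xi\geq c\int\nu_M|\FP_2g|^2M^{-1}d\xi.
\end{equation}
For $\de=0$ it is classical \cite{CIP}. For $\de\geq2$, see \cite{Bernhoff} and \cite[Section 4]{DL}. A Galilean transformation and a scaling reduce any $M$ to the normalized Maxwellian considered there.

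\begin{lemma}\label{liouville}
Let $g$ be continuous and axisymmetric on $\R\times\Xi$, with $wg$ bounded. Assume that $g=\CG Kg$ and that $\int v_1\psi g\,d\xi=0$ for all $x\in\R$ and $\psi\in\mathcal N$. Then $g=0$.
\end{lemma}
\begin{proof}
We first improve the decay in $\xi$. Fix $b\in(\frac1{4T},\frac1{2T})$. By \eqref{Kb}, for large $r$ the operator $\mathcal A=\chi_{\{|\xi|\geq r\}}\CG K$ has norm at most $1/2$ for the supremum norms on $\R\times\Xi$ with either of the weights $w$ and $w_b$. Since $g=\mathcal Ag+g\chi_{\{|\xi|<r\}}$, we have
\[
g=\sum_{k\geq0}\mathcal A^k\big(g\chi_{\{|\xi|<r\}}\big).
\]
This series converges for both weights. Hence $w_bg$ is bounded, and $g^2/M$ has Gaussian decay uniformly in $x$.

For $\psi\in\mathcal N$ we have $\int v_1\psi\,\FP_1g\,d\xi=-\int v_1\psi\,\FP_2g\,d\xi$. Since $\FP_1g\in M\mathcal N$, Lemma \ref{maxw}(iii) shows that the norm of $\FP_1g$ in $L^2(M^{-1}d\xi)$ is at most a constant times that of $\FP_2g$. Now $v_1\pa_xg+\nu_Mg=Kg$. By \eqref{gap}, the bounded function $e(x)=\int v_1g^2M^{-1}d\xi$ therefore satisfies
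\[
e'(x)\leq-c\int\nu_Mg^2M^{-1}d\xi\leq-c|e(x)|.
\]
If $e$ were positive at some point, it would be unbounded as $x\to-\infty$. If it were negative at some point, it would be unbounded as $x\to+\infty$. So $e=0$, and the first inequality gives $g=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
We treat $x\to+\infty$ with $M=M_+$. The other end is handled in the same way. Let
\[
\phi(x)=\sup_{x'\geq x}\|w(F(x')-M)\|_\infty.
\]
This function is bounded and nonincreasing, and it tends to $0$ by \eqref{limits}. It suffices to find $\ell>0$ such that $\phi(x+\ell)\leq\phi(x)/2$ for all $x\geq\ell$.

If there is no such $\ell$, there are $x_m\geq m$ and $z_m\geq x_m+m$ such that the functions
\[
g_m(x,\xi)=\frac{F(z_m+x,\xi)-M(\xi)}{\phi(x_m)}
\]
satisfy
\begin{equation}\label{norm}
\|wg_m(0)\|_\infty>\frac12,\qquad \|wg_m(x)\|_\infty\leq1\quad\text{for }x\geq-m.
\end{equation}
Their fluxes vanish, and
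\[
v_1\pa_xg_m+\nu_Mg_m=Kg_m+\phi(x_m)Q(g_m,g_m).
\]
By Lemma \ref{gain}, $w|Q(g_m,g_m)|\leq C\lxi$ for $x\geq-m$. By Lemma \ref{compact}, along a subsequence $g_m(x)\rightharpoonup g(x)$ for every $x$, and $w\lxi^{-1}(Kg_m-Kg)\to0$ uniformly in $\xi$ and locally uniformly in $x$. Integrating along characteristics as in Lemma \ref{limit}, and using $\phi(x_m)\to0$, we obtain
\[
\|w(g_m(x)-\CG Kg(x))\|_\infty\to0\qquad\text{for every }x.
\]
Thus $g$ may be identified with the continuous function $\CG Kg$, and it satisfies the assumptions of Lemma \ref{liouville}. Hence $g=0$ and $\|wg_m(0)\|_\infty\to0$. This contradicts \eqref{norm} and proves Theorem \ref{decay}.
\end{proof}

\end{document}
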